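\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Hn}{\mathcal{H}_n}

\begin{document}

\title{Fluctuations of eigenvalues of convex multi-matrix models
and the topological expansion at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider several coupled real symmetric, Hermitian or quaternion self-dual matrices whose
potential is a non-commutative polynomial with uniformly convex trace. The interaction may be
arbitrarily strong. We prove that the free energy and all cumulants of traces have complete
expansions in $n^{-1}$, with factorial bounds on the remainders, and that the coefficients are
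the analytic continuations of the generating functions of maps. For the eigenvalues of any
self-adjoint polynomial in the matrices we deduce the central limit theorem, an expansion of
smooth linear statistics, and the absence of outliers.
\end{abstract}

\section{Introduction and main results}\label{s:1}

Fix $d\ge1$ and let $\Hn$ be the space of $d$-tuples $M=(M_1,\dots,M_d)$ of $n\times n$ real
symmetric ($\beta=1$), Hermitian ($\beta=2$) or quaternion self-dual ($\beta=4$) matrices.
A multi-matrix model is a probability measure on $\Hn$ of the form
\begin{equation}\label{model}
\mathbf P_n(dM)=Z_n(V)^{-1}\exp\Big\{-\frac{n\beta}{2}\Tr V(M)\Big\}\,dM,
\end{equation}
where $V$ is a polynomial in $d$ non-commuting variables. Quaternion matrices are written as
complex matrices of size $2n$. In all three cases $\mathrm{tr}$ is the normalized trace and
$\mathrm{Tr}=n\,\mathrm{tr}$. We denote the joint cumulant of $r$ random variables by $\kappa_r$.

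Perturbation theory around the Gaussian potential $V_0=\frac12\sum M_i^2$ (see
\cite{tH,BIPZ}) gives the formal series
\begin{equation}\label{formal}
n^{-2}\log\frac{Z_n(V)}{Z_n(V_0)}\sim\sum_{j\ge0}F_jn^{-j},\qquad
n^{r-2}\kappa_r\big(\Tr P_1(M),\dots,\Tr P_r(M)\big)\sim\sum_{j\ge0}a_jn^{-j}.
\end{equation}
Here $P_1,\dots,P_r$ are polynomials, and $F_j$, $a_j$ are generating functions of maps on
surfaces of Euler characteristic $2-j$. A basic problem of the subject is to decide when these
\emph{topological expansions} describe the actual integrals.

For $d=1$ the eigenvalues have an explicit joint density, and much is known at strong coupling.
Johansson \cite{Jo} proved the central limit theorem (CLT) for linear statistics. Kriecherbauer
and Shcherbina \cite{KS} obtained the terms of order $n^{-1}$ in (\ref{formal}) for all $\beta>0$ and
all analytic potentials with a regular one-interval equilibrium measure. Complete expansions
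were found for $\beta=2$ in \cite{APS,EM} and for all $\beta$ by Borot and Guionnet \cite{BG}.

For $d\ge2$ there is in general no reduction to eigenvalues, and the results are mostly
perturbative. When $V-V_0$ is small, the leading term, the CLT and the complete expansion were
established by Guionnet and Maurel-Segala \cite{GM1,GM2,MS}; see also \cite{PS,FG}.
For the special coupling $\Tr M_1M_2$ the leading term is known at any strength \cite{Gu}.
For an arbitrary potential even the existence of the limit of the free energy is open; see
\cite{GM3}.

The natural non-perturbative class consists of the potentials for which $\Tr V$ is uniformly
convex. It is studied through the Langevin dynamics associated with (\ref{model}). Convexity
makes this dynamics a contraction in the Hilbert--Schmidt norm, and this suffices for the
leading order (see \cite{GS,Je}). Higher orders involve products of variations of the
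trajectory, which the Hilbert--Schmidt norm does not control. For this reason the finer results
require more than convexity. Analyticity of the limit and free transport were proved in
\cite{GS,DGS} under stronger, operator versions of convexity. The recent complete expansion of
Jekel, Nikitopoulos and Parraud \cite{JNP} assumes additional bounds on the second derivative
of the potential. To our knowledge, (\ref{formal}) has not been proved for general uniformly
convex potentials.

In this paper we show that convexity alone is enough. Our conditions are the following.

\medskip
\noindent\textbf{Condition C1.} \textit{$V=V_0+W$, where $W$ is a self-adjoint non-commutative
polynomial. For $\beta=1,4$ its coefficients are real.}

\medskip
\noindent\textbf{Condition C2.} \textit{For every $n$ the function $M\mapsto\Tr W(M)$ is convex
on $\Hn$.}

\begin{remark}
If $\Tr(V-cV_0)$ is convex for some $c>0$, then a rescaling of $M$ reduces $V$ to this form.
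Conditions C1, C2 are preserved when $W$ is multiplied by any $g\ge0$. They hold for every sum of
convex polynomials of real linear combinations of the $M_i$. An example is the matrix $\phi^4$
theory with positive mass on any finite graph.

They also hold for $W=\lambda(\sum M_i^2)^2+Q$, where $Q$ is any homogeneous quartic polynomial
satisfying C1, such as $-\sum[M_i,M_j]^2$, and $\lambda\ge\lambda_0(Q)$. Indeed, the second derivative of
$\Tr(\sum M_i^2)^2$ in the direction $A$ is at least $4\sum_{i,j}\Tr M_i^2A_j^2$, and by the
Schwarz inequality this sum dominates the second derivative of $\Tr Q$ up to a constant.
\end{remark}

Our first theorem concerns the cumulants of traces.

\begin{theorem}\label{t:1}
Assume C1, C2. For any polynomials $P_1,\dots,P_r$ there exist numbers
$a_j=a_j(P_1,\dots,P_r)$ and a constant $C$ such that for all $n\ge1$ and $m\ge0$
\begin{equation}\label{t1}
\Big|n^{r-2}\kappa_r\big(\Tr P_1(M),\dots,\Tr P_r(M)\big)-\sum_{j<m}a_jn^{-j}\Big|
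\le C^{m+1}\,m!\;n^{-m}.
\end{equation}
The constant depends on $W$ only through upper bounds for its degree and coefficients.
If $\beta=2$, then $a_j=0$ for odd $j$.
\end{theorem}

Taking $m=\lfloor n/C\rfloor$, we see that the series determines the cumulant up to an error
$\mathcal O(e^{-cn})$. Since the cumulants of order $r\ge3$ tend to zero, the theorem also contains the
CLT. For self-adjoint $P_i$ the variables $\Tr P_i(M)-na_0(P_i)$ converge jointly to Gaussian
variables with means $a_1(P_i)$ and covariances $a_0(P_i,P_j)$.

The second theorem treats the partition function and identifies the coefficients.

\begin{theorem}\label{t:2}
(i) Under C1, C2 there exist numbers $F_j$ and a constant $C$ such that for all $n\ge1$ and $m\ge0$
\begin{equation}\label{t2}
\Big|n^{-2}\log\frac{Z_n(V)}{Z_n(V_0)}-\sum_{j<m}F_jn^{-j}\Big|\le C^{m+1}\,m!\;n^{-m}.
\end{equation}
(ii) Let $W_0$ and $W_1$ satisfy C1, C2, and put $W_s=(1-s)W_0+sW_1$. The coefficients $a_j$ and $F_j$
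of the potential $V_0+W_s$ extend to holomorphic functions of $s$ in a neighborhood of $[0,1]$
which does not depend on $j$.

\noindent(iii) If $W_s=sW$, their Taylor series at $s=0$ are those of the Gaussian perturbation
theory, that is, the generating functions of connected maps of Euler characteristic $2-j$.
\end{theorem}

Thus the convex region contains no phase transition, at any order of the expansion.

We apply these results to the eigenvalues of $P(M)$, where $P$ is a self-adjoint polynomial. By
Theorem \ref{t:1} and Lemma \ref{l:apr} below, their empirical distribution converges in
probability to a compactly supported measure $\mu_P$.

\begin{theorem}\label{t:3}
Assume C1, C2 and let $P$ be self-adjoint.

\noindent(a) There exist compactly supported distributions $\nu_0=\mu_P,\nu_1,\dots$ such that for every
bounded $f\in C^\infty(\mathbb R)$ and every $m$
\[
\E\,\tr f(P(M))=\sum_{j<m}\nu_j(f)n^{-j}+\mathcal O(n^{-m}).
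\]
(b) If $f$ is real and has a bounded continuous derivative, then $\Tr f(P(M))-\E\,\Tr f(P(M))$
converges in distribution to a centered, possibly degenerate, Gaussian variable.

\noindent(c) The spectrum of $P(M)$ converges in probability to $\mathrm{supp}\,\mu_P$ in the
Hausdorff distance.
\end{theorem}

The main new step is Proposition \ref{p:1}. It says that, thanks to the noise, the linearized
Langevin dynamics contracts in the \emph{operator} norm at any coupling. The reason is a
property of free probability with no classical counterpart: the free Ornstein--Uhlenbeck
semigroup maps $L^2$ to $L^\infty$, with a bound independent of the number of variables
\cite{Bi,BS}. It follows that the trajectory is analytic in the coupling constant, in a domain
independent of $n$ and of time. Hence $M$ is within $e^{-ck}$ of a polynomial of degree $\mathcal O(k)$ in
Gaussian matrices. The expansions are then obtained by the polynomial method of Chen,
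Garza-Vargas, Tropp and van Handel \cite{CGTH,CGH}. We also borrow the Gaussian rotation argument of Maurey
and Pisier \cite{Pi}, and the use of invariance and concentration to bound operator norms in convex
models (cf. \cite{Je}).

Section \ref{s:2} derives Theorems \ref{t:1} and \ref{t:2} from Proposition \ref{p:1}, which is
proved in Section \ref{s:3}. Section \ref{s:4} contains the proof of Theorem \ref{t:3}. The a
priori bounds are proved in Section \ref{s:5}.

\section{Proof of Theorems \ref{t:1}, \ref{t:2}}\label{s:2}

For a tuple of matrices we use the norms
\[
|M|^2=\sum_i\Tr M_i^*M_i,\qquad \|M\|_2=n^{-1/2}|M|,\qquad \|M\|=\max_i\|M_i\|_{\rm op}.
\]
On $\Hn$ we have $\|M\|\le|M|\le\sqrt{dn}\,\|M\|$. We fix upper bounds for the degree and the
coefficients of $W$, and denote the first of them by $D\ge2$. All estimates are uniform over the $W$ which
satisfy C1, C2 and these bounds. The constants $C,c>0$ may change from line to line and never depend on $n$.

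The gradient $V'$ of $\Tr V$ is the tuple of cyclic derivatives of $V$. It is thus a tuple of
non-commutative polynomials independent of $n$. We denote its first two differentials by $V''$ and $V'''$.
By C2, $V''(X)$ is a symmetric operator on $\Hn$ and $V''(X)\ge1$.

Let $S_t$ be the Brownian motion in $\Hn$ with variance $4t/(n\beta)$ in each unit direction.
The measure (\ref{model}) is invariant for the Langevin equation
\begin{equation}\label{L}
X_t=X_0-\int_0^tV'(X_s)\,ds+S_t.
\end{equation}
By convexity, (\ref{L}) has a global solution for every continuous path $S$, and the solution
is a smooth function of $X_0$ and $S$. If $\widetilde X$ is a solution driven by $S+\gamma$, where
$\gamma_0=0$, then
\begin{equation}\label{HS}
|X_t-\widetilde X_t|\le e^{-t}|X_0-\widetilde X_0|+\|\gamma\|_*,\qquad
\|\gamma\|_*^2=\int|\dot\gamma_s|^2ds.
\end{equation}
The linearized flow is defined by $\partial_tJ_{t,s}=-V''(X_t)J_{t,s}$, $J_{s,s}=1$. It satisfies
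\begin{equation}\label{J}
|J_{t,s}\Phi|\le e^{-(t-s)}|\Phi|.
\end{equation}
We shall use the next two statements, which are proved in Sections \ref{s:5} and \ref{s:3} respectively.

\begin{lemma}\label{l:apr}
For every $R_0$ there exists $C$ such that, for deterministic $X_0$ with $\|X_0\|\le R_0$ and all $t,u\ge0$,
\[
\Prob\Big\{\sup_{t\le s\le t+1}\|X_s\|>C(1+u)\Big\}\le e^{-nu^2}.
\]
The same bound holds for $\|M\|$ under (\ref{model}).
\end{lemma}

\begin{proposition}\label{p:1}
Fix $R_0$, and let $X_0,\Phi\in\Hn$ be deterministic with $\|X_0\|\le R_0$, $\|\Phi\|\le1$.
There exists $C$ such that for every $t\ge0$
\begin{equation}\label{p1a}
\limsup_{n\to\infty}\ \sup_{W,X_0,\Phi}\E\|J_{t,0}\Phi\|\le Ce^{-t/2}.
\end{equation}
Moreover, there exist $T\ge1$, $c>0$ and $n_0$ such that for $n\ge n_0$ and all such $W,X_0,\Phi$
\begin{equation}\label{p1b}
\Prob\{\|J_{T,0}\Phi\|>1/4\}\le e^{-cn}.
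\end{equation}
\end{proposition}

For $z\in\mathbb C$ let $X^z_t$ be the solution of (\ref{L}) with $X_0=0$ and with $V'$ replaced by
$V_0'+zW'$. It takes values in $\Hn+i\Hn$ and may a priori blow up. The process $G_t=X_t^0$ is
Gaussian, and
\begin{equation}\label{mild}
X_t^z=G_t-z\int_0^te^{-(t-s)}W'(X^z_s)\,ds.
\end{equation}

\begin{lemma}\label{l:z}
There exist $\delta\in(0,1)$ and $R$ with the following property. Put
$\Omega=\{z:\mathrm{dist}(z,[0,1])<\delta\}$. For $t\ge1$ and $n\ge Ct$, with probability at
least $1-Ce^{-cn}$, the solution $X^z$ exists on $[0,t]$ and satisfies $\|X_s^z\|\le R+2$ there,
for all $z\in\Omega$ simultaneously.
\end{lemma}

\textbf{Proof.} For $x\in[0,1]$ the polynomial $xW$ satisfies C1, C2. By Lemma \ref{l:apr} there is
$R$ such that $\|X^x_s\|\le R$ on any given unit time interval with probability at least $1-e^{-n}$.
Take $T$ from Proposition \ref{p:1} with $R_0=R$.

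Fix $x\in[0,1]$ and $z$ with $|z-x|\le\delta$, and put $\Delta_s=X^z_s-X_s^x$. As long as $\|X^x_s\|\le R$ and
$\|\Delta_s\|\le1$, we have
\[
\dot\Delta_s=-(V_0+xW)''(X^x_s)\Delta_s+\rho_s,\qquad\|\rho_s\|\le C(\|\Delta_s\|^2+\delta).
\]
Let $J^{(j)}$ be the linearized flow along $X^x$ from time $jT$ to time $(j+1)T$, extended by complex linearity.
Suppose that $\|X^x_s\|\le R$ on this interval. The Gronwall inequality in the norm $\|\cdot\|$ gives a constant
$C_T\ge1$ such that, for $a=1/(2C_T)$ and $\delta=a^2$, the bound $\|\Delta_{jT}\|\le a$ implies
\[
\sup_{jT\le s\le(j+1)T}\|\Delta_s\|\le C_Ta=\frac12,\qquad
\|\Delta_{(j+1)T}-J^{(j)}\Delta_{jT}\|\le C_Ta^2=\frac a2.
\]
The tuples $X^x_{jT}$ and $\Delta_{jT}$ are independent of the increments of $S$ after time $jT$. We may therefore
apply (\ref{p1b}), conditionally on the past, to the Hermitian and the anti-Hermitian parts of
$\Delta_{jT}/a$. This gives $\|J^{(j)}\Delta_{jT}\|\le a/2$, and hence $\|\Delta_{(j+1)T}\|\le a$,
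outside an event of probability $2e^{-cn}$. Since $\Delta_0=0$, induction on $j$ shows that for each
fixed $z\in\Omega$ we have $\|X^z_s\|\le R+1$ on $[0,t]$ with probability at least $1-Cte^{-cn}$.

By the Gronwall inequality again, this bound for $z$ implies the bound $R+2$ for all $z'$ with
$|z'-z|\le e^{-Ct}$. It remains to take a union bound over a net in $\Omega$ with at most $Ce^{2Ct}$ points.
$\square$

\medskip

By a \emph{Gaussian polynomial} of degree $p$ we mean a finite sum of integrals, over bounded domains
of times $s_1,s_2,\dots$, of words of length at most $p$ in the components of $G_{s_1},G_{s_2},\dots$,
with bounded weights independent of $n$. We recall the standard consequence of the Wick formula (see
\cite{BIPZ} for $\beta=2$ and \cite{BP} for $\beta=1,4$).

\medskip
\noindent\textbf{(W)} \textit{If $Q_1,\dots,Q_r$ are Gaussian polynomials whose degrees sum to $p$, then
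$\kappa_r(\tr Q_1,\dots,\tr Q_r)$ is the value at $h=1/n$ of a polynomial in $h$ of degree at most $p+r$.
This polynomial is divisible by $h^{2r-2}$, and it is even if $\beta=2$.}
\medskip

\noindent Indeed, the cumulant is a sum over connected maps, and a map of Euler characteristic $\chi\le2$ contributes a
multiple of $h^{2r-\chi}$.

\begin{proposition}\label{p:2}
For every $k\ge1$ there is a self-adjoint $d$-tuple $Y_k$ of Gaussian polynomials of degree $Dk+1$ with the following
properties. It is a polynomial of degree at most $k$ in the coefficients of $W$. For each $n\ge Ck$
it can be coupled with a tuple $M$ of law (\ref{model}) so that
\begin{gather}
\Prob\big\{\|M\|\le C,\ \|Y_k\|\le C,\ \|M-Y_k\|_2\le Ce^{-ck}\big\}\ge1-Ce^{-cn},\label{p2a}\\
\E(1+\|Y_k\|)^p\le C^{pk},\qquad 1\le p\le n/k.\label{p2b}
\end{gather}
\end{proposition}

\textbf{Proof.} Let $X^z_k=\sum_jz^j\Xi_j$ be the Taylor series at $z=0$ of the solution at time $k$.
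Iteration of (\ref{mild}) shows that $\Xi_j$ is a tuple of Gaussian polynomials of degree $Dj+1$, homogeneous
of degree $j$ in $W$. Put $g=\sup_{s\le k}\|G_s\|$. If $|z|\le c(1+g)^{-D}$, then (\ref{mild}) gives
$\|X_s^z\|\le g+1$ for $s\le k$. By the Cauchy estimate,
\begin{equation}\label{Xi}
\|\Xi_j\|\le\big(C(1+g)\big)^{Dj+1}.
\end{equation}

We sum the series by a conformal map. Let $\omega$ map the unit disc conformally onto $\Omega$, with
$\omega(0)=0$ and $\omega'(0)>0$. By symmetry $\omega$ has real Taylor coefficients, and $\omega(w_1)=1$ for some
$w_1\in(0,1)$. Writing $[w^l]$ for the coefficient of $w^l$, we have
\[
X_k^{\omega(w)}=\sum_{l\ge0}B_lw^l,\qquad B_l=\sum_{j\le l}\big([w^l]\omega^j\big)\,\Xi_j.
\]
We define $Y_k=\sum_{l\le k}B_lw_1^l$. Since $|\omega|\le2$, we have $|[w^l]\omega^j|\le2^j$, so
(\ref{Xi}) gives $\|Y_k\|\le(C(1+g))^{Dk+1}$. By Lemma \ref{l:apr} for $W=0$,
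$\Prob\{g>C(1+u)\}\le ke^{-nu^2}$. This proves (\ref{p2b}).

On the event of Lemma \ref{l:z} with $t=k$, the function $X_k^{\omega(w)}$ is holomorphic and bounded by
$R+2$ in the whole disc. Hence $\|B_l\|\le R+2$, which gives $\|Y_k\|\le C$ and $\|Y_k-X^1_k\|\le Cw_1^k$.

Finally, let $M$ be the value at time $k$ of the solution of (\ref{L}) driven by the same $S$, with an
independent initial value of law (\ref{model}). By (\ref{HS}) and Lemma \ref{l:apr}, we have $\|M\|\le C$ and
$\|M-X_k^1\|_2\le Ce^{-k}$ with probability at least $1-2e^{-n}$. $\square$

\medskip

The next lemma converts polynomial approximation into an asymptotic expansion. Its proof is given after that
of Theorem \ref{t:1}.

\begin{lemma}\label{l:G}
Let $c\in(0,1]$ and let $b\ge1$ be an integer. Let $F(n)$ be a sequence of numbers, and let $q_0=0,q_1,q_2,\dots$ be
polynomials with $\deg q_k\le bk$. Suppose that
\[
|F(n)-q_k(1/n)|\le e^{-ck}\qquad\text{for all }k\ge0,\ n\ge b\max(k,1).
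\]
Then, with $B=Cb^3$ and with constants $C$ depending only on $c$,
\begin{equation}\label{disc}
|q_k(h)-q_{k-1}(h)|\le12e^{-ck/2}\qquad\text{for complex }|h|\le 1/(Bk),\ k\ge1.
\end{equation}
The limits $\alpha_j=\lim_k[h^j]q_k$ exist, $|\alpha_j|\le C(CB)^jj!$, and
\[
\Big|F(n)-\sum_{j<m}\alpha_jn^{-j}\Big|\le C(CB)^m\,m!\;n^{-m}\qquad\text{for all }m\ge0,\ n\ge b.
\]
\end{lemma}

\textbf{Proof of Theorem \ref{t:1}.} Put $F(n)=\kappa_r(\tr P_1(M),\dots,\tr P_r(M))$, and let $q_k(1/n)$ be
the same cumulant with $M$ replaced by $Y_k$. By (W), $q_k$ is a polynomial of degree at most $Ck$.

On the event in (\ref{p2a}) the traces $\tr P_i(M)$ and $\tr P_i(Y_k)$ are bounded and differ by at most
$Ce^{-ck}$. By the Schwarz inequality, (\ref{p2b}) and Lemma \ref{l:apr}, the complementary event contributes at most
$C^ke^{-cn/2}$ to their mixed moments of order at most $r$. This is less than $e^{-k}$ if $n\ge bk$ and $b$ is a
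large constant. A cumulant is a polynomial in the mixed moments, so
\[
|F(n)|\le C,\qquad |F(n)-q_k(1/n)|\le Ce^{-ck}\quad(n\ge bk).
\]
We apply Lemma \ref{l:G} to $F/C$. By (W), the resulting coefficients $\alpha_j$ of $F$ vanish for $j<2r-2$, and also for odd $j$ if
$\beta=2$. Put $a_j=\alpha_{j+2r-2}$, multiply by $n^{2r-2}$, and use $(m+2r-2)!\le C^{m+1}m!$. This gives
(\ref{t1}) for $n\ge b$. For $n<b$ it follows from $|F(n)|\le C$ and $|a_j|\le C^{j+1}j!$ after an increase of $C$.
$\square$

\medskip

\textbf{Proof of Lemma \ref{l:G}.} We use two classical inequalities of Bernstein. If a complex polynomial $p$ of degree
$K$ satisfies $|p|\le1$ on $[-1,1]$, then
\begin{equation}\label{Bern}
|p'(y)|\le\frac{K}{\sqrt{1-y^2}}\quad(-1<y<1),\qquad
|p(y)|\le\big|y+\sqrt{y^2-1}\big|^K\quad(y\in\mathbb C),
\end{equation}
where the root is chosen so that the last modulus is at least $1$.

We first prove a weak form of the interpolation inequality of \cite{CGH}. There is an absolute constant $C_0\ge1$ such that, if $\deg Q\le K$ with $K\ge1$ and
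$|Q(1/n)|\le1$ for all $n\ge N=70K$, then
\begin{equation}\label{interp}
|Q(h)|\le2e^{C_0K\sqrt\eta}\qquad\text{for }|h|\le\eta/N,\quad 0<\eta\le1/2.
\end{equation}
Put $p(x)=Q(x/N)(1-x)^K$ and $\mu=\max_{[0,1]}|p|$; we may assume $\mu>0$. On $[0,\frac12]$ we have
$|Q(x/N)|\le2^K\mu$. By (\ref{Bern}) it follows that $|Q(x/N)|\le12^K\mu$ on $[0,1]$. Hence the maximum $\mu$ is
attained at a point $x_*\le11/12$. If $x_*=0$, then $\mu\le1$ by continuity. Otherwise choose $n\ge N$ with
$N/(n+1)<x_*\le N/n$. Then $N/n-x_*\le x_*/N$ and $N/n<15/16$. By (\ref{Bern}),
$|p'|\le8K\mu/\sqrt{x_*}$ between $x_*$ and $N/n$. Therefore $\mu\le1+8K\mu/N$, so $\mu\le2$.
The second inequality of (\ref{Bern}), applied to $p$ on $[0,1]$, now gives (\ref{interp}).

Put $v_k=q_k-q_{k-1}$, so that $|v_k(1/n)|\le6e^{-ck}$ for $n\ge bk$. Inequality (\ref{interp}) with $K=bk$ and
$\eta=(c/2C_0b)^2$ gives (\ref{disc}) with $B=70b/\eta$. Hence
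\[
|[h^j]v_k|\le12e^{-ck/2}(Bk)^j.
\]
Since $\sum_ke^{-ck/2}k^j\le C^{j+1}j!$, the series $\alpha_j=\sum_k[h^j]v_k$ converges and satisfies the stated bound.

Let $k_n=\lfloor n/2B\rfloor$. Then $F(n)$ differs from $\sum_{k\le k_n}v_k(1/n)$ by at most $e^{-ck_n}$. For
$k\le k_n$ the remainder of order $m$ in the Taylor series of $v_k(1/n)$ is at most $24e^{-ck/2}(Bk/n)^m$. For
$k>k_n$ we have $2Bk/n>1$, so the sum of the first $m$ Taylor terms is at most $24e^{-ck/2}(2Bk/n)^m$. The error $e^{-ck_n}$ is
bounded by the last expression with $k=k_n+1$. Summation over $k$ completes the proof. $\square$

\medskip

\textbf{Proof of Theorem \ref{t:2}.} Let $\E_s$ and $\kappa_r$ refer to the potential $V_0+W_s$, and put
$\dot W=W_1-W_0$. Differentiation of (\ref{model}) gives
\begin{equation}\label{ds}
\begin{split}
\partial_s\log Z_n(V_0+W_s)&=-\frac{n\beta}2\,\E_s\Tr\dot W,\\
\partial_s\kappa_r(\Tr P_1,\dots,\Tr P_r)&=-\frac{n\beta}2\,\kappa_{r+1}(\Tr P_1,\dots,\Tr P_r,\Tr\dot W).
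\end{split}
\end{equation}
Theorem \ref{t:1} holds uniformly in $s\in[0,1]$. Integrating the first identity for $W_s=sW$, we obtain (i).

The polynomials $q_k$ from the proof of Theorem \ref{t:1} are also polynomials in $s$, of degree at most $Ck$.
The bound (\ref{disc}) holds for them, up to a constant factor, for all $s\in[0,1]$. By (\ref{Bern}) it remains true, with
$e^{-ck/4}$ in place of $e^{-ck/2}$, for $s$ in a fixed complex neighborhood of $[0,1]$. The series
$\sum_k[h^j](q_k-q_{k-1})$ converges uniformly there, so every $a_j$ is holomorphic. Now integrate (\ref{ds}) in $s$ and compare
the expansions of both sides. We get
\[
\partial_sF_j=-\frac\beta2a_j(\dot W),\qquad
\partial_sa_j(P_1,\dots,P_r)=-\frac\beta2a_j(P_1,\dots,P_r,\dot W).
\]
The first relation completes the proof of (ii). For $W_s=sW$, iteration of these relations expresses the $l$th
derivatives at $s=0$ as $(-\beta/2)^l$ times the coefficients of Gaussian cumulants with $l$ additional factors $\Tr W$.
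These are the terms of the perturbation series, which proves (iii). $\square$

\section{Uniform bounds for the linearized flow}\label{s:3}

In this section we prove Proposition \ref{p:1}. Put $\Psi_t=J_{t,0}\Phi$ and assume $n\ge3$. Let $\mathcal G$ be the group $SO(n)$,
$U(n)$ or $Sp(n)$ for $\beta=1,2,4$ respectively, and let $U\in\mathcal G$ be Haar distributed and independent of $S$.
The equations for $X$ and $\Psi$ commute with conjugation by $\mathcal G$, and the law of $S$ is invariant.
Thus replacing $(X_0,\Phi)$ by $(UX_0U^*,U\Phi U^*)$ does not change the joint law of the processes $\|X_s\|$ and $\|\Psi_s\|$.
After this replacement $X_t$ and $\Psi_t$ are smooth functions of $(U,S)$.

Let $Z(U,S)$ be one of these two functions. The norms of its partial differentials are
\[
L_U=\sup_{|A|\le1}\Big|\frac{d}{d\epsilon}Z(e^{\epsilon A}U,S)\big|_{\epsilon=0}\Big|,\qquad
L_S=\sup_{\|\gamma\|_*\le1}\Big|\frac{d}{d\epsilon}Z(U,S+\epsilon\gamma)\big|_{\epsilon=0}\Big|,
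\]
where $A$ runs over the Lie algebra of $\mathcal G$. With $S'$ an independent copy of $S$, we introduce the two averages
\[
\overline Z=\E_UZ,\qquad T_\theta Z=\E_{S'}Z(U,S\cos\theta+S'\sin\theta),\qquad0<\theta\le\pi/2.
\]
The operator $T_\theta$ is the Ornstein--Uhlenbeck semigroup. It multiplies the $j$th Wiener chaos by $\cos^j\theta$.
We shall bound $\Psi_t$ by means of the decomposition
\begin{equation}\label{dec}
\Psi_t=(\Psi_t-\overline\Psi_t)+(\overline\Psi_t-T_\theta\overline\Psi_t)+T_\theta\overline\Psi_t.
\end{equation}
The first two terms are controlled by the following lemma, proved in Section \ref{s:5}.

\begin{lemma}\label{l:av}
With a constant $C$ depending only on $d$,
\[
\E\|Z-\overline Z\|\le C\,\E L_U,\qquad \E\|Z-T_\theta Z\|\le C\theta\,\E L_S.
\]
\end{lemma}

For the third term we need two more lemmas. Divide $[0,t]$ into $N$ equal intervals, and let
$\Gamma=(\Gamma_1,\dots,\Gamma_N)$ be the increments of $S$ over them, divided by $\sqrt{2t/N}$. The $\Gamma_i$ are
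independent and have the law (\ref{model}) with $V=V_0$.

\begin{lemma}\label{l:Eu}
Given $t,R_0,\eta>0$, there exist $N$, $K$ and, for each $W$, tuples $p$, $q$ of non-commutative polynomials of degree at most $K$
such that, for all large $n$ and uniformly in $W$, $\|X_0\|\le R_0$ and $\|\Phi\|\le1$,
\[
\E\|X_t-p(X_0,\Gamma)\|^2+\E\|\Psi_t-q(X_0,\Phi,\Gamma)\|^2\le\eta^2.
\]
The coefficients of $p$ and $q$ are bounded uniformly in $W$.
\end{lemma}

\textbf{Proof.} Let $(p,q)$ be the result of the Euler scheme with $N$ steps for the pair $(X,\Psi)$. By Lemma \ref{l:apr} and
(\ref{BM}) below, the following holds with probability at least $1-(t+1+N)e^{-n}$: we have $\|X_s\|\le C$ on $[0,t]$, and on each
of the $N$ intervals the oscillation of $S$ in the norm $\|\cdot\|$ is at most $C\sqrt{t/N}$. On this event
$\|\Psi_s\|\le e^{Cs}$, and the discrete Gronwall inequality in the norm $\|\cdot\|$ bounds the error of the scheme by
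$C_tN^{-1/2}$ for large $N$. Here $C_t$ does not depend on $n$ or $N$, and we fix $N$ accordingly.
The complementary event contributes $o(1)$, because $\|\Psi_t\|\le\sqrt{dn}$ by (\ref{J}), while
$\|X_t\|$, $\|p\|$ and $\|q\|$ have moments bounded uniformly in $n$. $\square$

\begin{lemma}\label{l:ultra}
Let $Q:\Hn^N\to\Hn$ be a polynomial map of degree at most $K$ which commutes with conjugation by $\mathcal G$. Then for $n>2K+2$
\[
\E\|T_\theta Q(\Gamma)\|\le C_\theta\big(\E\|Q(\Gamma)\|_2^2\big)^{1/2}+\varepsilon_n\big(\E\|Q(\Gamma)\|^2\big)^{1/2}.
\]
Here $C_\theta$ depends only on $\theta$, and $\varepsilon_n\to0$ depends only on $K$, $N$, $d$, $\beta$.
\end{lemma}

\textbf{Proof.} We combine three known facts.

1. A polynomial map of degree at most $j$ from tuples of self-adjoint matrices to matrices, which commutes with conjugation by
$O(n)$, $U(n)$ or $Sp(n)$, is a linear combination of words of length at most $j$, with coefficients that are
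polynomials in traces of words \cite{Pr}. The same is true for $SO(n)$ if $n>2j+2$, since $SO(n)$-invariant tensors of rank less
than $n$ are $O(n)$-invariant.

2. For a free semicircular family $s$ of any size in a tracial $C^*$-probability space with trace $\tau$, an element $\xi$ of the $l$th Wigner chaos satisfies
$\|\xi\|\le(l+1)\tau(\xi^*\xi)^{1/2}$. This is Bo\.zejko's form of the Haagerup inequality; see \cite[Theorem 5.3.4]{BS}.
The chaoses are orthogonal, so every non-commutative polynomial $f$ of degree at most $j$ satisfies
$\|f(s)\|\le(j+1)^{3/2}\tau(f(s)^*f(s))^{1/2}$. The right side vanishes only for $f=0$.

3. For every non-commutative polynomial $f$ we have $\tr f(\Gamma)\to\tau(f(s))$ and $\|f(\Gamma)\|\to\|f(s)\|$ in probability
as $n\to\infty$. See \cite{HT} for $\beta=2$ and \cite{Sch} for $\beta=1,4$.

The non-commutative polynomials of degree at most $K$ form a finite-dimensional space, and the convergence in 3 is uniform on its bounded
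sets. Hence there is an event $\mathcal E_n$ with $\Prob(\mathcal E_n)\to1$ on which
\begin{equation}\label{Haag}
\|f(\Gamma)\|\le2(j+1)^{3/2}\|f(\Gamma)\|_2\quad\text{for all }j\le K\text{ and all $f$ of degree at most $j$}.
\end{equation}

Let $Q=\sum_{j\le K}Q_j$ be the Wiener chaos decomposition. Each $Q_j$ is a polynomial map of degree at most $j$ which commutes with
conjugation. By 1, for every value of $\Gamma$ the components of $Q_j(\Gamma)$ lie in the span of the words of length at most $j$,
so (\ref{Haag}) applies to them. Since $\E\|Q_j\|_2^2\le\E\|Q\|_2^2$, we get
\[
\E\,\mathbf 1_{\mathcal E_n}\|T_\theta Q\|\le2\sum_{j\ge0}(j+1)^{3/2}\cos^j\theta\;\big(\E\|Q\|_2^2\big)^{1/2}.
\]
On the complement of $\mathcal E_n$ we use the Schwarz inequality and $\E\|T_\theta Q\|^2\le\E\|Q\|^2$. $\square$

\medskip

\textbf{Proof of Proposition \ref{p:1}.} Let $y_n(t)$ be the supremum in (\ref{p1a}), and let $y(t)=\limsup_ny_n(t)$.
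Put $\lambda_s=(1+\|X_s\|)^D\|\Psi_s\|$. Lemma \ref{l:apr} and the deterministic bound $\|\Psi_s\|\le\sqrt{dn}$ give
\begin{equation}\label{lam}
\E\lambda_s\le Cy_n(s)+o(1),
\end{equation}
where $C$ and the error term do not depend on $s$. For the same reasons the functions $y_n$ are bounded on every bounded interval,
uniformly in $n$.

An infinitesimal variation of the data and of the noise changes $\Psi_t$ by
\[
\delta\Psi_t=J_{t,0}\,\delta\Phi-\int_0^tJ_{t,s}\,V'''(X_s)[\delta X_s,\Psi_s]\,ds.
\]
Each word in $V'''(X_s)[\delta X_s,\Psi_s]$ contains exactly one factor $\delta X_s$ and one factor $\Psi_s$. Estimating the
former in the norm $|\cdot|$ and all other factors in the operator norm, we obtain from (\ref{J})
\[
|\delta\Psi_t|\le e^{-t}|\delta\Phi|+C\int_0^te^{-(t-s)}\lambda_s|\delta X_s|\,ds.
\]
For a variation $\gamma$ of the noise we have $\delta\Phi=0$ and $|\delta X_s|\le\|\gamma\|_*$ by (\ref{HS}). For a variation $A$ of $U$
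the initial data change by their commutators with $A$, so $|\delta\Phi|\le C|A|$ and $|\delta X_s|\le Ce^{-s}|A|$. Thus for $Z=\Psi_t$
\begin{equation}\label{LL}
L_S\le C\int_0^te^{-(t-s)}\lambda_s\,ds,\qquad L_U\le Ce^{-t}\Big(1+\int_0^t\lambda_s\,ds\Big).
\end{equation}
Together with Lemma \ref{l:av} and the Jensen inequality, this bounds the first two terms of (\ref{dec}).

For the third term take $q$ from Lemma \ref{l:Eu} and put $Q(\Gamma)=\E_Uq(UX_0U^*,U\Phi U^*,\Gamma)$. This is a polynomial map
which commutes with conjugation. We have $\E\|\overline\Psi_t-Q\|^2\le\eta^2$, and $\E\|Q\|^2$ is bounded uniformly in $n$.
By (\ref{J}), $\|\overline\Psi_t\|_2\le\sqrt d\,e^{-t}$. Lemma \ref{l:ultra} therefore gives
\[
\E\|T_\theta\overline\Psi_t\|\le\eta+C_\theta\sqrt d\,(e^{-t}+\eta)+o(1),\qquad n\to\infty,
\]
uniformly in $W$, $X_0$, $\Phi$. The constant $C_\theta$ does not depend on $N$ or $K$, so we can let $\eta\to0$ after $n\to\infty$.
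Combining this with (\ref{dec}), (\ref{lam}), (\ref{LL}) and the Fatou lemma, we obtain
\[
y(t)\le Ce^{-t}\Big(1+\int_0^ty(s)\,ds\Big)+C\theta\int_0^te^{-(t-s)}y(s)\,ds+C_\theta\sqrt d\,e^{-t},
\]
where $C$ depends neither on $t$ nor on $\theta$. Fix $\theta$ so that $C\theta\le1/2$. Then $u(t)=e^ty(t)$ satisfies
\[
u(t)\le C'+\int_0^t\Big(Ce^{-s}+\frac12\Big)u(s)\,ds.
\]
By the Gronwall inequality $u(t)\le C'e^{C+t/2}$, which is (\ref{p1a}).

To prove (\ref{p1b}) we return to deterministic initial data and choose $T\ge1$ with $y(T)<1/32$. Let $\mathcal K$ be the set of
paths $S$ for which $\|\Psi_T\|\le1/8$ and $\sup_{s\le T}\|X_s\|\le R_1$. If $R_1$ and $n$ are large, then $\Prob(\mathcal K)\ge1/2$ by
the Markov inequality and Lemma \ref{l:apr}. Let $\epsilon\in(0,1]$. By the Gaussian isoperimetric inequality, with probability at least
$1-e^{-\beta n\epsilon^2/8}$ we can write $S=\widetilde S+\gamma$ with $\widetilde S\in\mathcal K$ and $\|\gamma\|_*\le\epsilon$.

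Let $\widetilde X,\widetilde\Psi$ correspond to $\widetilde S$. Then $|X_s-\widetilde X_s|\le\epsilon$ and
$\|\widetilde\Psi_s\|\le e^{CT}$ for $s\le T$. Moreover,
\[
\Psi_T-\widetilde\Psi_T=-\int_0^TJ_{T,s}\big(V''(X_s)-V''(\widetilde X_s)\big)\widetilde\Psi_s\,ds.
\]
Hence $\|\Psi_T-\widetilde\Psi_T\|\le|\Psi_T-\widetilde\Psi_T|\le C\epsilon e^{CT}$. For a small $\epsilon$ independent of $n$ this is at most $1/8$.
$\square$

\section{Linear eigenvalue statistics and absence of outliers}\label{s:4}

\textbf{Proof of Theorem \ref{t:3}.} Choose $\Lambda\ge1$ so that $\|P(M)\|\le\Lambda$ whenever $\|M\|\le C$, with $C$ from (\ref{p2a}).

(a) For $l\ge1$ put $f_l(x)=\mathsf T_l(x/\Lambda)$, where $\mathsf T_l$ is the Chebyshev polynomial. On $[-\Lambda,\Lambda]$ we have $|f_l|\le1$ and
$|f_l'|\le l^2$, and everywhere $|f_l(x)|\le(2+2|x|)^l$. We repeat the proof of Theorem \ref{t:1} for
$F(n)=\E\,\tr f_l(P(M))$ and $q_k(1/n)=\E\,\tr f_l(P(Y_k))$, keeping track of $l$.

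The degree of $q_k$ is at most $Clk$. On the event in (\ref{p2a}) the two traces differ by at most $Cl^2e^{-ck}$, by the Hoffman--Wielandt
inequality. The complementary event contributes at most $C^{lk}e^{-cn/2}$ if $n\ge Clk$. Thus Lemma \ref{l:G} applies to $F/(Cl^2)$ with
$b=b_0l$, where $b_0$ and $c$ do not depend on $l$. It gives numbers $\nu_j(f_l)$ such that for $n\ge b_0l$
\begin{equation}\label{cheb}
|\nu_j(f_l)|\le C_jl^{3j+2},\qquad
\Big|\E\,\tr f_l(P(M))-\sum_{j<m}\nu_j(f_l)n^{-j}\Big|\le C_ml^{3m+2}n^{-m}.
\end{equation}

On $[-\Lambda,\Lambda]$ a smooth $f$ has an expansion $f=c_0+\sum_{l\ge1}c_lf_l$, where
$|c_l|\le C_pl^{-p}\|f\|_{C^p[-\Lambda,\Lambda]}$ for every $p$. So $\nu_j(f)=c_0\delta_{j0}+\sum_lc_l\nu_j(f_l)$ defines a distribution
supported in $[-\Lambda,\Lambda]$. Replacing $f$ by its partial sum over $l\le\sqrt n$ changes $\E\,\tr f(P(M))$ by less than any power of
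$n^{-1}$, because the event $\|P(M)\|>\Lambda$ contributes at most $C^{\sqrt n}e^{-cn}$. It remains to sum (\ref{cheb}) over $l\le\sqrt n$.

(b) By C2 the measure (\ref{model}) satisfies the Poincar\'e inequality
$\mathrm{Var}\,H\le\frac{2}{n\beta}\E|\nabla H|^2$. For $H=\Tr f(P(M))$ we have
$|\nabla H|\le C\sqrt n\,(1+\|M\|)^{\deg P}\|f'(P(M))\|$. By Lemma \ref{l:apr}, for every real polynomial $g$
\[
\limsup_{n\to\infty}\mathrm{Var}\,\Tr(f-g)(P(M))\le C\sup_{[-\Lambda,\Lambda]}|f'-g'|^2.
\]
The right side can be made arbitrarily small, and the CLT holds for $g$ by Theorem \ref{t:1}. Hence it holds for $f$.

(c) Let $M^0$ have the law (\ref{model}) and be independent of $S$. Let $M$ and $X_t$ be the values at time $t$ of the solutions of (\ref{L}) started
at $M^0$ and at $0$. Then
\[
M-X_t=\int_0^1J^{[u]}_{t,0}M^0\,du,
\]
where $J^{[u]}$ is the linearized flow along the solution started at $uM^0$. We condition on $M^0$ and apply (\ref{p1a}) on the
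event $\|M^0\|\le C$, taking $t$ large. Then we approximate $X_t$ by Lemma \ref{l:Eu}. For every $\eta\in(0,1/2)$ this gives a tuple of polynomials $p$ such that
$\|M-p(\Gamma)\|\le\eta$ and $\|M\|\le C$ with probability at least $1-\eta$, for all large $n$.

Let $Q$ be a self-adjoint polynomial. On the above event the ordered eigenvalues of $Q(M)$ and of $Q(p(\Gamma))$ differ by at most $C\eta$.
Both empirical distributions have deterministic limits. Therefore the quantile functions of these limits differ by at most $C\eta$, and so do the right
endpoints of their supports. By \cite{HT,Sch} the largest eigenvalue of $Q(p(\Gamma))$ converges to the right endpoint of the support of its limiting
distribution. Since $\eta$ is arbitrary, the largest eigenvalue of $Q(M)$ converges in probability to $\max\mathrm{supp}\,\mu_Q$.

Apply this to $Q=g(P)$, where $g$ is a real polynomial approximating $\mathrm{dist}(\cdot,\mathrm{supp}\,\mu_P)$ uniformly on
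$[-\Lambda,\Lambda]$. It follows that the largest distance from an eigenvalue of $P(M)$ to $\mathrm{supp}\,\mu_P$ tends to zero in probability. Conversely,
by weak convergence every neighborhood of a point of $\mathrm{supp}\,\mu_P$ contains an eigenvalue with probability tending to one. $\square$

\section{Appendix: proof of the a priori bounds}\label{s:5}

Our matrices are Hermitian of size at most $2n$. Taking a $1/4$-net of the unit sphere, we obtain at most $e^{Cn}$ linear functionals
$\varphi(M)=(M_iv,v)$ on $\Hn$ such that $|\varphi(M)|\le|M|$ and $\|M\|\le2\max_\varphi|\varphi(M)|$. A union bound shows that
for a random $Z\in\Hn$
\begin{equation}\label{net}
\Prob\{|\varphi(Z)|>u\}\le2e^{-cnu^2/L^2}\ \text{ for all }\varphi,\ u>0\quad\Longrightarrow\quad\E\|Z\|\le CL.
\end{equation}
In particular $\E\|S_t\|\le C\sqrt t$. Gaussian concentration and the Doob inequality then give
\begin{equation}\label{BM}
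\E\sup_{s\le t}\|S_s\|\le C\sqrt t,\qquad \Prob\Big\{\sup_{s\le t}\|S_s\|>C\sqrt t\Big\}\le e^{-n}.
\end{equation}

\textbf{Proof of Lemma \ref{l:av}.} The path $S^\vartheta=S\cos\vartheta+S'\sin\vartheta$ and its derivative in $\vartheta$ are independent
copies of $S$. By the Jensen inequality,
\[
\E\|Z-T_\theta Z\|\le\E\|Z(U,S)-Z(U,S^\theta)\|\le\theta\,\E\|\mathcal D_SZ[S']\|,
\]
where $\mathcal D_SZ$ is the differential of $Z$ in $S$ at the point $(U,S)$. Given $(U,S)$, each $\varphi(\mathcal D_SZ[S'])$ is a centered
Gaussian variable with variance at most $4L_S^2/(n\beta)$. So (\ref{net}) gives the second inequality.

For the first one, choose a random element $A$ of the Lie algebra, independent of $(U,S)$, such that $e^A$ is Haar distributed and
$\|A\|\le\pi$. After conjugation by an independent Haar element we may assume that the law of $A$ is invariant under $\mathcal G$.
The element $e^AU$ is independent of $U$. For each $s\in[0,1]$ the element $e^{sA}U$ is Haar distributed and independent of $A$. Hence
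\[
\E\|Z-\overline Z\|\le\E\|Z(U,S)-Z(e^AU,S)\|\le\E\|\mathcal D_UZ[A]\|,
\]
where $\mathcal D_UZ$ is the linear map whose norm is $L_U$.

Here we may replace $A$ by $OAO^*$, with $O$ an independent Haar element of $\mathcal G$. For fixed $U,S,A$ the function
$O\mapsto\varphi(\mathcal D_UZ[OAO^*])$ is Lipschitz with constant $2\pi L_U$ in the norm $|\cdot|$. Its mean is zero, because the mean of
$OAO^*$ is central and the center acts trivially by conjugation. On $\mathcal G$, a function with Lipschitz constant $L$ deviates from its mean by
more than $u$ with probability at most $2e^{-cnu^2/L^2}$; see \cite[Theorem 5.17]{Me}. It remains to apply (\ref{net}). $\square$

\medskip

\textbf{Proof of Lemma \ref{l:apr}.} By C2 we have $2(X,V'(X))\ge|X|^2-|V'(0)|^2$, and $|V'(0)|^2\le Cn$. The It\^o formula
gives $\E|X_t|^2\le Cn$ for all $t$. If $n\le2$, this already implies $\E\|X_t\|\le C$.

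For $n\ge3$ replace $X_0$ by $UX_0U^*$ as in Section \ref{s:3}. By (\ref{HS}), the function $Z=X_t$ has $L_S\le1$ and
$L_U\le2\sqrt d\,R_0$. Lemma \ref{l:av} with $\theta=\pi/2$ gives $\E\|X_t-\E X_t\|\le C$. The components of $\E X_t$ commute with $\mathcal G$
and are therefore scalar, so $\|\E X_t\|\le\E\|X_t\|_2\le C$. Thus $\E\|X_t\|\le C$ for all $t$ and $n$.

We return to deterministic $X_0$. By (\ref{HS}), both $\|X_t\|$ and $\sup_{t\le s\le t+1}\|X_s\|$ are Lipschitz functions of $S$ with constant $1$ in the
norm $\|\cdot\|_*$. Each of them therefore exceeds its mean by $u$ with probability at most $e^{-\beta nu^2/8}$. In particular all moments of $\|X_t\|$ are bounded
uniformly in $t$ and $n$. Then (\ref{L}) and (\ref{BM}) give
\[
\E\sup_{t\le s\le t+1}\|X_s\|\le\E\|X_t\|+\int_t^{t+1}\E\|V'(X_s)\|\,ds+C\le C',
\]
and the first assertion follows. For fixed $n$, (\ref{HS}) shows that the law of $X_t$ converges to (\ref{model}) as $t\to\infty$. This gives the second assertion.
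$\square$

\end{document}
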